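\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\pos}{{\rm pos}}
\newcommand{\ov}{\overline}

\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Free by cyclic groups, cube complexes and the strongest Tits alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every free by cyclic group acts freely on a CAT(0) cube complex,
as conjectured by Wise. We also prove that every free by cyclic group has a
finite index subgroup in which each non abelian subgroup maps onto the free
group of rank 2. Button obtained both statements for tubular free by cyclic
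groups. Here nothing is assumed about the monodromy.
\end{abstract}

\section{Introduction}

A free by cyclic group will mean a group $G=F\rtimes_\phi\Z$ with $F$ free of
finite rank. When $G$ is word hyperbolic, Hagen and Wise \cite{hwhyp} showed
that it acts properly and cocompactly on a CAT(0) cube complex. By Agol's
theorem \cite{agol} a finite index subgroup of $G$ then embeds in a right angled
Artin group. By Antol\'{\i}n and Minasyan \cite{am} this subgroup satisfies the
strongest Tits alternative: each of its subgroups, finitely generated or not,
is torsion free abelian or surjects $F_2$.

Without hyperbolicity this argument breaks down, since Gersten's free by cyclic
group \cite{ger} has no free action on a finite dimensional CAT(0) cube complex
and does not virtually embed in a right angled Artin group. Nevertheless Wise
\cite{wtub} found a free action of Gersten's group on an infinite dimensional
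CAT(0) cube complex, and Conjecture 1.8 of that paper asserts that all free by
cyclic groups act freely on CAT(0) cube complexes. Button \cite{but} proved the
conjecture for those free by cyclic groups which are tubular, that is which
split as finite graphs of groups with $\Z^2$ vertex groups and $\Z$ edge
groups. He also proved that these groups virtually satisfy the strongest Tits
alternative.

The furthest progress on the conjecture that we know of is by Hagen and Wise
\cite{hwpoly}. They prove it when $\phi$ grows linearly and a certain splitting
has ``good edge measurements'', which includes Button's case. They also prove
it when $\phi$ grows polynomially, $G$ is ``unbranched'' and the linearly
growing pieces of $G$ are virtually tubular. They leave the general linear case
open, and raise the possibility of a counterexample of quadratic growth.

We remove the word tubular from both of Button's statements. Theorem \ref{free}
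says that every free by cyclic group acts freely on a CAT(0) cube complex, and
Theorem \ref{main} says that every free by cyclic group virtually satisfies the
strongest Tits alternative. As in \cite{wtub,but,hwpoly}, cube complexes need
not be finite dimensional or locally finite.

Section 2 constructs free actions when $\phi$ grows polynomially. Such a group
is virtually built up by splittings over cyclic subgroups, and walls can be
continued across a splitting only if the numbers of walls on its two sides
agree. We use two kinds of walls, which meet this requirement for different
reasons. The first kind avoid the edge groups altogether, and cut all of $F$
apart from finitely many conjugacy classes of cyclic subgroups. They are made by
pairing walls which are far apart along an axis, an idea taken from
\cite{hwpoly}. The second kind are so nearly parallel to $F$ that each edge
group crosses them in one direction only, so the numbers agree for homological
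reasons. They can be made to cut any one element, and are modelled on Button's
choice of equitable sets.

Section 3 treats an arbitrary $\phi$. Now $G$ is hyperbolic relative to
polynomially growing free by cyclic groups, and it has virtually special Dehn
fillings by a theorem of Dahmani, Krishna and Mutanguha \cite{dkm}. Theorem
\ref{rel}, which is not restricted to free by cyclic groups, shows that such
fillings allow us to pass from free actions of the peripheral subgroups to a
free action of the whole group. Section 4 uses the same splittings and fillings
to establish the strongest Tits alternative, and Section 5 contains examples
showing the limits of both theorems.

\section{Polynomially growing groups acting freely}

Let $G$ be a torsion free group. A {\it class} on $G$ will mean an element
$\beta$ of $H^1(G;\Z\Omega)$, where $\Omega$ is a $G$-set and $\Z\Omega$ is the
free abelian group on $\Omega$. Let $b$ be a cocycle representing $\beta$. For
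$g\neq 1$ the group $H^1(\langle g\rangle;\Z\Omega)=\Z\Omega/(g-1)\Z\Omega$ is
free abelian on the $\langle g\rangle$-orbits in $\Omega$, and the restriction
of $\beta$ to $\langle g\rangle$ records the sum of the coefficients of $b(g)$
over each orbit. We say that $\omega\in\Omega$ {\it cuts} $g$ if the sum over
the orbit of $\omega$ is non zero, and that $\beta$ cuts $g$ if some $\omega$
does.

By the cocycle identity, the sum for $\omega$ and $g$ equals the sum for
$h\omega$ and $hgh^{-1}$. By transfer, $\beta$ cuts $g$ if and only if it cuts
$g^n$, for any $n\neq 0$. The direct sum of finitely many classes cuts whatever
one of them cuts. Finally, by Shapiro's lemma a class on a finite index subgroup
induces a class on $G$ which cuts every element that was cut before.

\begin{lem}\label{cut}
If a finite index subgroup of the torsion free group $G$ has a class cutting all
of its non trivial elements then $G$ acts freely on a CAT(0) cube complex.
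\end{lem}
\begin{proof}
By the remarks above $G$ itself has such a class. The finitely supported
functions $\Omega\to\R$, tiled by unit cubes, form a CAT(0) cube complex on
which $G$ acts by $x\mapsto gx+b(g)$. If $g$ fixes $x$ then $b(g)=x-gx$, all of
whose orbit sums vanish.
\end{proof}

A homotopy equivalence $f$ of a finite connected graph $\Theta$ is
{\it triangular} if it fixes every vertex and the edges can be oriented and
listed as $e_1,\ldots,e_n$ so that $f(e_i)=e_iu_i$, where $u_i$ is a possibly
trivial closed path using only $e_1,\ldots,e_{i-1}$. We then call the
fundamental group $G=F\rtimes\Z$ of the mapping torus triangular too, and write
$\chi:G\to\Z$ for the projection. Bestvina, Feighn and Handel \cite{bfh1,bfh2}
showed that a polynomially growing outer automorphism has a positive power with
a triangular representative. Thus the corresponding free by cyclic group is
virtually triangular.

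If $\Theta$ is a point then $G=\Z$. Otherwise let $e_n$ run from $v$ to $w$, and
let $t_v,t_w$ be the loops of the mapping torus traced out by these vertices.
The 2-cell traced out by $e_n$ gives the relation $e_n^{-1}t_ve_n=u_nt_w$. Hence
removing $e_n$ expresses $G$ as an amalgamated product of two triangular groups
with fewer edges, or as an HNN extension of one with stable letter in $F$. In
both cases the edge group is generated by an element $c$ with $\chi(c)=1$. We
denote the Bass--Serre tree by $T$.

\begin{lem}\label{basic}
Let $G$ be triangular.\\
(i) $G$ is residually torsion free nilpotent.\\
(ii) $F$ acts freely on the edges of $T$. If $g^k$ fixes an edge for some
$k\neq0$ then so does $g$.\\
(iii) The stabiliser of a line in $T$ is abelian and meets $F$ in a cyclic group.
\end{lem}
\begin{proof}
The map $f$ acts unipotently on $H_1(F)$, hence on each free abelian group
$\gamma_iF/\gamma_{i+1}F$. So each $G/\gamma_iF$ is torsion free nilpotent,
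which gives (i) and shows that roots in $G$ are unique. The first part of (ii)
holds because $\chi(c)=1$. If $g^k=c^j$ then $j=k\chi(g)$ and so
$g=c^{\chi(g)}$, which gives the second part. No element reflects a line, since
its square would fix the line pointwise. Thus a commutator in the stabiliser of
a line fixes that line and lies in $F$, so is trivial. Abelian subgroups of $F$
are cyclic.
\end{proof}

We now construct the first kind of walls. The set $\mathcal Q$ is needed only to
make the induction work.

\begin{prop}\label{vert}
Let $G$ be triangular and let $\mathcal Q\subseteq G\setminus\{1\}$ be finite.
There are a class $\beta$ on $G$ which cuts no element of $\mathcal Q$, and
finitely many cyclic subgroups of $F$, such that $\beta$ cuts every element of
$F$ which is not conjugate in $G$ into one of these subgroups.
\end{prop}
\begin{proof}
We induct on the number of edges, the case $G=\Z$ being trivial. Apply the
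inductive hypothesis to each of the one or two vertex groups $G_v$, using a
finite set which contains generators of the incident edge groups. We also
arrange that every elliptic element of $\mathcal Q$ has a conjugate in one of
these finite sets. This gives classes $\beta_v\in H^1(G_v;\Z\Omega_v)$ which
vanish on the incident edge groups. Let $\Omega'$ be the disjoint union of the
$G$-sets $G\times_{G_v}\Omega_v$. By the Mayer--Vietoris sequence there is a
class in $H^1(G;\Z\Omega')$ whose restriction to each $G_v$ is the image of
$\beta_v$ under $\Z\Omega_v\subseteq\Z\Omega'$.

Orient the edge set $E(T)$ invariantly and fix a vertex $x$. Sending $g$ to the
1-chain $[x,gx]$ defines a class in $H^1(G;\Z E(T))$. For this class an edge
cuts $g$ exactly when $g$ is hyperbolic and the edge is on its axis. Let
$\beta_0$ be the direct sum of our two classes, on
$\Omega=\Omega'\sqcup E(T)$. Let $\pos:\Omega\to T$ be the equivariant map which
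sends $\Omega_v$ to $v$ and each edge to its midpoint. We must alter $\beta_0$
so that it no longer cuts the hyperbolic elements of $\mathcal Q$.

Let $\mathcal A$ be the set of axes of the conjugates of these elements. As
stabilisers of lines are abelian, we can choose for each $\alpha\in\mathcal A$ a
hyperbolic element $z_\alpha$ with axis $\alpha$ so that
$z_{g\alpha}=gz_\alpha g^{-1}$. There is an integer $D$ such that distinct
members of $\mathcal A$ overlap in length at most $D$. Indeed the translation
lengths of the $z_\alpha$ are bounded, so if $\alpha\cap\alpha'$ is long then
the commutator of $z_\alpha$ and $z_{\alpha'}$ fixes an edge. It is therefore
trivial, which forces $\alpha=\alpha'$.

Let $\Omega_\alpha$ consist of those $\omega\in\Omega$ which, for $\beta_0$, cut
some conjugate of an element of $\mathcal Q$ having axis $\alpha$. Then
$\Omega_{g\alpha}=g\Omega_\alpha$. By Lemma \ref{basic} (iii) each element of
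$\mathcal Q$ has at most one conjugate with axis $\alpha$, and only finitely
many orbits of this conjugate cut it. Hence there is an integer $r$ such that
$\pos(\Omega_\alpha)$ lies within $r$ of $\alpha$ for every $\alpha$. Put
$m=2D+4r+2$, and let $\Omega^*$ be the quotient of $\Omega\times\{+,-\}$ by the
$G$-invariant equivalence relation generated by
\[(\omega,+)\sim(z_\alpha^m\omega,-)\qquad
(\alpha\in\mathcal A,\ \omega\in\Omega_\alpha).\]
We have two equivariant maps $j_\pm:\Omega\to\Omega^*$ and we set
$\beta=j_+\beta_0-j_-\beta_0$.

The elliptic elements of $\mathcal Q$ are not cut by $\beta_0$, so they are not
cut by $\beta$. If $q\in\mathcal Q$ has axis $\alpha$ then the restriction of
$\beta_0$ to $\langle q\rangle$ is represented by some $y\in\Z\Omega_\alpha$. It
is also represented by $z_\alpha^my$, because $z_\alpha$ commutes with $q$.
Since $j_+y=j_-z_\alpha^my$, the class $\beta$ does not cut $q$.

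To see what $\beta$ does cut, take distinct equivalent pairs
$(\omega_0,\epsilon_0)$ and $(\omega_k,\epsilon_k)$. They are joined by a chain
with
\[\omega_{i-1}\in\Omega_{\alpha_i},\qquad
\omega_i=z_{\alpha_i}^{\epsilon_{i-1}m}\omega_{i-1},\qquad
\epsilon_i=-\epsilon_{i-1}.\]
We may assume that $\alpha_i\neq\alpha_{i+1}$, as two successive steps along the
same axis cancel. The segment $J_i$ from $\pos(\omega_{i-1})$ to
$\pos(\omega_i)$ has length at least $m$, and lies in $\alpha_i$ except within
$r$ of its ends. Successive segments therefore overlap in length at most
$D+2r<m/2$. It follows that
\begin{equation}\label{start}
[\pos(\omega_0),\pos(\omega_k)]\mbox{ begins with the first $D+2$ units of }J_1.
\end{equation}
In particular $\Omega_v\times\{+,-\}$ injects into $\Omega^*$, so $\beta$ cuts
every element of $G_v$ which is cut by $\beta_v$. This deals with the elliptic
elements of $F$.

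Now let $g$ be hyperbolic with axis $\gamma\notin\mathcal A$. There is an edge
$e$ of $\gamma$, with midpoint $p$, such that the segment of $\gamma$ of length
$D+2$ running forwards from $p$ lies in no member of $\mathcal A$. Otherwise, as
successive such segments overlap in length $D+1$, one member of $\mathcal A$
would contain them all. At most one $\alpha\in\mathcal A$ contains the segment
of $\gamma$ of length $D+2$ running backwards from $p$. If there is one, choose
the sign $\epsilon$ so that $z_\alpha^{\epsilon}$ moves $p$ along $\alpha$ away
from this segment, and otherwise choose either sign. For a chain starting at
$(e,\epsilon)$ we have $e\subseteq\alpha_1$ and hence $J_1\subseteq\alpha_1$. By
our choices the first $D+2$ units of $J_1$ are not contained in $\gamma$, so by
(\ref{start}) the chain cannot end at an edge of $\gamma$. Thus the orbit sum of
$\beta$ for $j_\epsilon(e)$ and $g$ is $\pm1$, and $\beta$ cuts $g$.

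The remaining elements of $F$ lie in the cyclic groups $F\cap\Stab(\alpha)$ for
$\alpha\in\mathcal A$, and these fall into finitely many conjugacy classes.
\end{proof}

The second kind of walls will take care of the exceptions.

\begin{prop}\label{hor}
If $G$ is triangular then each non trivial $a\in F$ is cut by some class on $G$.
\end{prop}
\begin{proof}
By Marshall Hall's theorem, the immersed loop representing the conjugacy class
of $a$ lifts to an embedded circle in a finite cover of $\Theta$. Some power of
$f$ lifts to a map of this cover which fixes every vertex, and this lift is
triangular. On passing to a finite index subgroup we may therefore assume that
$a$ is represented by an embedded circle in $\Theta$. Let $e_k$ be the highest
edge of this circle, and let $G_0$ be the triangular group given by the
component of $e_1\cup\cdots\cup e_k$ containing it. Then $G_0$ is an HNN
extension, and the exponent sum of the stable letter is a homomorphism
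$\psi:G_0\to\Z$ with $\psi(a)=\pm1$. We obtain $G$ from $G_0$ by finitely many
amalgamations and HNN extensions of the kind described before Lemma \ref{basic}.

Let $I=\Z\times\{1,-1\}$ and call $n$ the height of $(n,\epsilon)\in I$. Suppose
that $\Omega$ is a countable set containing $I$, and that $A\subseteq\Omega$
meets $I$ in the points of positive height. We consider permutations $p$ of
$\Omega$ which depend on an integer $N$ and are defined for all large $N$. Write
$I(L)$ for the set of points of $I$ whose height is at most $LN$ in modulus. Say
that $p$ has {\it speed} $k\in\Z$ if\\
(a) for each $L$ and all large $N$, the permutations $p^{\pm1}$ map $I(L)$ into
$I$ and change heights there by $\pm kN+O(1)$;\\
(b) for some $L$ and all large $N$, the symmetric difference of $A$ and $pA$
lies in $I(L)$ and $|A\setminus pA|-|pA\setminus A|=2kN$.\\
Here the implied constants may depend on $p$ and $L$ but not on $N$. If $p$ and
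$p'$ have speeds $k$ and $k'$ then $pp'$ has speed $k+k'$ and $p^{-1}$ has speed
$-k$.

We start with $\Omega=I$, on which $g\in G_0$ acts by
\[g(n,\epsilon)=(n+N\chi(g)+\epsilon\psi(g),\epsilon),\]
so that $g$ has speed $\chi(g)$. We claim that, on enlarging $\Omega$ and $A$,
this action extends to $G$ with every $g$ having speed $\chi(g)$. This will
finish the proof. For on fixing a large $N$ we have the cocycle
$g\mapsto 1_{gA}-1_A$ with values in $\Z\Omega$, and its value at $a$ has sum
$\pm1$ over the $\langle a\rangle$-orbit $\Z\times\{1\}$.

Suppose that the action has been extended to the group $H$ at some stage. If the
next group is $H*_{\langle c\rangle}H'$ then we let $h\in H'$ act as
$c^{\chi(h)}$. Otherwise the next group is $\langle H,s\,|\,scs^{-1}=d\rangle$,
where $\chi(c)=\chi(d)=1$ and $\chi(s)=0$. In this case we first add to $A$, and
also to its complement, countably many copies of every transitive $\Z$-set, on
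which $H$ acts through $\chi$. Speeds are unaffected.

Let $N$ be large. By (a) and (b) we have $cA\subseteq A$, and the set
$D_c=A\setminus cA$ has exactly $2N$ points. It consists of points of $I$ with
heights between $1$ and $N+O(1)$, and includes all those with heights between
$1$ and $N-O(1)$. Each $c$-orbit meeting both $A$ and its complement contains
exactly one point $y$ of $D_c$, and $c^jy\in A$ precisely when $j\geq0$. The same
statements hold for $d$. Choose a bijection $s:D_c\to D_d$ which is the identity
on $D_c\cap D_d$. It changes heights by $O(1)$. Extend it by setting
$s(c^jy)=d^js(y)$.

Every other orbit of $c$ or of $d$ lies wholly inside $A$ or wholly outside it,
and on each side both permutations have infinitely many orbits of every finite
or infinite length. Hence $s$ extends to a permutation of $\Omega$ with $sA=A$
and $scs^{-1}=d$. Each point of $I(L)$ has the form $c^jy$ with $y\in D_c$ and
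$|j|\leq 2L+1$. So (a) for $c$ and $d$ shows that $s$ maps $I(L)$ into $I$ and
changes heights there by $O(1)$. By symmetry the same is true of $s^{-1}$. Thus
$s$ has speed $0$, which proves the claim.
\end{proof}

\begin{thm}\label{poly}
If $\phi$ grows polynomially then $F\rtimes_\phi\Z$ acts freely on a CAT(0) cube
complex.
\end{thm}
\begin{proof}
Pass to a triangular subgroup of finite index. Take the direct sum of the class
$\chi$, the class in Proposition \ref{vert} for $\mathcal Q=\emptyset$, and one
class from Proposition \ref{hor} for each non trivial exceptional cyclic
subgroup. This cuts every non trivial element, so Lemma \ref{cut} applies.
\end{proof}

\section{All free by cyclic groups acting freely}

In this section classes arise as follows. Let $G$ act on a connected graph $X$,
and let $(A_\omega)_{\omega\in\Omega}$ be sets of vertices with
$gA_\omega=A_{g\omega}$. Suppose that the two ends of any edge are separated by
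only finitely many of the $A_\omega$. We call this a {\it wall system}. For a
vertex $x$ we have the cocycle
\[b(g)=\sum_{\omega\in\Omega}\bigl(1_{A_\omega}(gx)-1_{A_\omega}(x)\bigr)\omega,\]
whose class does not depend on $x$. If $g^nx\in A_\omega$ and
$g^{-n}x\notin A_\omega$ for all large $n$ then the orbit sum telescopes to 1,
so $\omega$ cuts $g$. If a group acts freely on a CAT(0) cube complex then by
\cite{hag}, after a cubical subdivision, each non trivial element translates
along a combinatorial geodesic line. So the halfspaces form a wall system
cutting all non trivial elements.

We will twice need the following standard fact.

\begin{lem}\label{loc}
Given $\delta$ and $c$ there are $L$ and $c'$ as follows. Let $E$ be a connected
subgraph of a $\delta$-hyperbolic graph, and suppose that any two vertices of
$E$ at distance $d\leq L$ are joined in $E$ by a path of length at most $d+c$.
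Then $E$ is $c'$-quasiconvex.
\end{lem}
\begin{proof}
Shortest paths in $E$ are $L$-local $(1,c)$-quasigeodesics, so for large $L$ they
are uniformly Hausdorff close to geodesics.
\end{proof}

Now let $G$ be finitely presented and torsion free, with a normal subgroup $K$
such that $\Gamma=G/K$ is hyperbolic and is the fundamental group of a compact
special cube complex. Let $C$ be the universal cover of this complex. Attach
finitely many loops to the 1-skeleton of $\Gamma\backslash C$, and map the
fundamental group of the resulting graph onto $G$ so that the new loops go into
$K$ and the induced map to $\Gamma$ is the natural one. Let $X$ and
$Y=K\backslash X$ be the covers of this graph with deck groups $G$ and $\Gamma$.
Thus $Y$ is the 1-skeleton of $C$ with some loops attached. As $G$ is finitely
presented, there is $\ell\geq1$ such that $\pi_1X$ is normally generated by
loops of length at most $\ell$.

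We identify a convex subcomplex $B$ of $C$ with the full subgraph of $Y$ on its
vertices. Write $B^{+1}$ for the union of the cubes meeting $B$, and $B^{+r}$
for the result of doing this $r$ times. These are again convex
(\cite{hwcomb} Section 4). A subgraph of $Y$ {\it carries} $g\in K$ if $g$
preserves a component of its preimage in $X$. Call a homomorphism $\rho:K\to Q$
{\it local} if, for each $k\in K$, the elements $g\in G$ with
$\rho(gkg^{-1})\neq1$ lie in finitely many cosets of $K$.

The next proposition extends walls from $Q$ to $G$. Specialness is used only
through the connected intersection theorem of Haglund and Wise (\cite{hwcomb}
Theorem 4.25), which we take in the form stated by Shepherd \cite{shep}. Given
finitely many based local isometries from compact cube complexes to a compact
virtually special one, there is a finite cover in which the based elevations are
embedded and every non empty collection of them has connected intersection.

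\begin{prop}\label{ext}
Let $\rho:K\to Q$ be a local surjection, where $Q$ acts freely on a CAT(0) cube
complex $\mathcal D$. Let $Z_0$ be a finite convex subcomplex of $C$. Then some
class on $G$ cuts every $g\in K\setminus\ker\rho$ which is carried by $Z_0$.
\end{prop}
\begin{proof}
We pull back the hyperplanes of $\mathcal D$ to $X$, and then enclose the
resulting walls in larger sets whose translates form a locally finite family.
The integer $r$ below depends only on $C$ and $\ell$, and is specified in Step 3.

\medskip\noindent{\it Step 1: pulling back.}
Let $\hat Y=\ker\rho\backslash X$, a cover of $Y$ with deck group $Q$. There are
finitely many $\Gamma$-orbits of loops of length at most 4 in $Y$, so by
locality all but finitely many such loops lift to loops in $\hat Y$. The
fundamental group of the graph of a convex subcomplex is normally generated by
such loops. On enlarging $Z_0$ we may therefore assume that the cover $\hat Y$
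is trivial over every convex subcomplex disjoint from $Z_0$.

Put $R=r+\ell+1$ and $Z=Z_0^{+R}$. Let $W_1,\ldots,W_m$ be the hyperplanes dual
to the edges leaving $Z$, and let $H_j$ be the halfspace of $W_j$ disjoint from
$Z$. Each vertex outside $Z$ lies in some $H_j$. Also $H_j^{+R}$ misses $Z_0$,
so we can choose a section $s_j$ of $\hat Y$ over $H_j^{+R}$. Writing $N(W_j)$
for the carrier of $W_j$, set
\[B_0=Z,\qquad B_j=N(W_j)^{+\ell}\ \ (j\geq1),\qquad U_i=B_i^{+r},\qquad
M=\bigcup_{i=0}^mB_i.\]
Thus $U_j\subseteq H_j^{+R}$ for $j\geq1$. Any path of length at most $\ell$
which meets $Z$ or some $N(W_j)$ lies in $M$.

For a vertex $y\notin Z$ put $s(y)=s_j(y)$, where $j$ is least with $y\in H_j$.
For $y\in Z$ let $s(y)$ be any lift of $y$ to $\hat Y$. Fix a vertex $o$ of
$\mathcal D$, and define a $Q$-equivariant map $\sigma$ from the vertices of
$\hat Y$ to those of $\mathcal D$ by $\sigma(qs(y))=qo$. For a hyperplane
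$\omega$ of $\mathcal D$, let $\Delta_\omega$ be the set of edges of $\hat Y$
whose ends are sent by $\sigma$ to opposite sides of $\omega$. Then:\\
(i) each edge of $\Delta_\omega$ lies over $Z$ or over an edge dual to some
$W_j$;\\
(ii) $\sigma$ takes finitely many values on each sheet $qs_j(U_j)$.\\
For (ii), note that $Z$ is finite and that $s_j$ and $s_k$ differ by a constant
element of $Q$ on the convex set $H_j^{+R}\cap H_k^{+R}$.

\medskip\noindent{\it Step 2: passing to a compact quotient.}
Take $L\geq r$ large, so that in particular the $B_i^{+L}$ contain a common base
vertex. Apply the connected intersection theorem to $B_0^{+L}$ and the complexes
$\Stab_\Gamma(W_j)\backslash B_j^{+L}$. We obtain a finite index subgroup
$\Gamma'\leq\Gamma$. Put $\Gamma'_0=1$ and $\Gamma'_j=\Stab_{\Gamma'}(W_j)$. Then:
\begin{quote}
$(*)$ If some translates $\gamma_\nu B_{i_\nu}^{+L}$ with $\gamma_\nu\in\Gamma'$
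have a common vertex, then the cosets $\gamma_\nu\Gamma'_{i_\nu}$ have a common
element.
\end{quote}
To see this, join the image of the common vertex to the base vertex by a path in
the intersection of the relevant elevations. The lift of this path stays in each
of our translates, and ends at a translate of the base vertex by some
$\gamma\in\Gamma'$. As the elevations are embedded, $\gamma$ lies in each coset.

Let $\ov U_i$ be the image of $U_i$ in $\Gamma'\backslash Y$ and let
$\ov U=\bigcup\ov U_i$. We build a principal $Q$-cover $\hat U\to\ov U$. Over
$\ov U_0\cong U_0$ take the restriction of $\hat Y$. Over $\ov U_j$, for
$j\geq1$, take a trivial cover with a section $\bar s_j$. By $(*)$ any
intersection of the $\ov U_i$ is the image of the corresponding intersection of
the $U_i$. Over $\ov U_0\cap\ov U_j$ identify $\bar s_j$ with $s_j$. Over
$\ov U_j\cap\ov U_k$ identify $\bar s_j$ with $q_{jk}\bar s_k$, where $q_{jk}$ is
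the constant such that $s_j=q_{jk}s_k$ on $U_j\cap U_k$. These identifications
agree on triple intersections, because they do so in $\hat Y$. By construction
there is a $Q$-equivariant graph map
\[\mu:\hat Y|_{\bigcup U_i}\longrightarrow\hat U\]
covering the projection to $\ov U$, which is the identity over $U_0$ and sends
$s_j$ to $\bar s_j$.

\medskip\noindent{\it Step 3: the holonomy is trivial on $X$.}
Let $E$ be the component of $\Gamma'M$ containing $M$. We claim that if a loop
in $X$ lies over $E$ then its image in $\ov U$ lifts to a loop in $\hat U$.

Let $Y$ be $\delta$-hyperbolic, with $\delta$ an integer. Each $B_j$ is convex
and meets $Z$, so $M$ is $2\delta$-quasiconvex however large $Z$ is. By $(*)$,
two vertices of $E$ at distance at most $L$ lie in a single translate
$\gamma M\subseteq E$. Hence, $L$ being large, Lemma \ref{loc} applies to the
$2\delta$-neighbourhood of $E$ with $c=8\delta$, and $E$ is quasiconvex with a
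constant depending only on $\delta$. Consequently nearest point projection to
$E$ sends adjacent vertices to within some distance $c_1=c_1(\delta)\geq1$ of
each other. We take $r=c_1\ell$. Extend this projection to a map $p:Y\to Y$
which is the identity on $E$ and sends every other edge to a geodesic. The image
of $p$ lies over $\ov U$.

A loop in $E$ which lifts to a loop in $X$ is fixed by $p$. It is a product of
conjugates of loops $\lambda$ in $Y$ which have length at most $\ell$ and lift to
loops in $X$. So it suffices to show that each $p(\lambda)$ has trivial holonomy
in $\hat U$. If $p(\lambda)$ meets some $\gamma B_j$ with $\gamma\in\Gamma'$ and
$j\geq1$ then it lies in $\gamma U_j$, and $\hat U$ is trivial over $\ov U_j$.
Suppose that it does not. A vertex of $E$ in no such $\gamma B_j$ lies, along
with all of its neighbours, in a $\Gamma'$-translate of $Z$. It is therefore the
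projection of no other vertex. As the translates of $Z$ are disjoint, we find
that $p(\lambda)=\lambda$ lies in a single $\gamma Z$. Now $\gamma^{-1}\lambda$
lifts to a loop in $X$, hence in $\hat Y$, and applying $\mu$ proves the claim.

\medskip\noindent{\it Step 4: the wall system.}
Let $\tilde M$ be a component of the preimage of $M$ in $X$, and let $\tilde E$
be the component of the preimage of $E$ containing it. By Step 3 the map
$\tilde E\to\ov U$ lifts to a map $\eta:\tilde E\to\hat U$. We choose the lift
which agrees on $\tilde M$ with the projection to $\hat Y$ followed by $\mu$.
Let $G'$ be the preimage of $\Gamma'$ in $G$ and let $H=\Stab_{G'}(\tilde E)$.
By uniqueness of lifts there is a homomorphism $\theta:H\to Q$ with
$\eta h=\theta(h)\eta$. For each hyperplane $\omega$ of $\mathcal D$ define the
set of edges
\[\Sigma_\omega=\eta^{-1}(\mu(\Delta_\omega))\subseteq\tilde E,\]
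so that $h\Sigma_\omega=\Sigma_{\theta(h)\omega}$.

The preimage under $\mu$ of an edge of $\hat U$ consists of at most one edge over
$U_0$, together with edges in at most one sheet $qs_j(U_j)$ for each $j$. So by
(ii) each edge of $\tilde E$ lies in $\Sigma_\omega$ for only finitely many
$\omega$. Distinct $G'$-translates of $\tilde E$ are disjoint and $G'$ has finite
index in $G$. Hence each edge of $X$ lies in only finitely many members of the
family $(g\Sigma_\omega)$, indexed by $G\times_H\{\mbox{hyperplanes of }
\mathcal D\}$. It follows that the vertex sets of the components of all the
graphs $X\setminus g\Sigma_\omega$ form a wall system.

Let $g\in K\setminus\ker\rho$ be carried by $Z_0$. After conjugating in $K$, it
translates along a bi-infinite path $\Lambda$ in $\tilde M$ lying over $Z_0$.
Having subdivided $\mathcal D$ at the outset, we can take a hyperplane $\omega$
crossing a combinatorial axis of $\rho(g)$. Let $\Sigma'\subseteq\Sigma_\omega$
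be the set of edges of $\tilde M$ which project into $\Delta_\omega$. The orbit
of $\omega$ under $\rho(g)$ is infinite, and only finitely many hyperplanes
separate any two vertices of $\mathcal D$. Thus $\sigma$ sends the two ends of
$\Lambda$ to opposite sides of $\omega$, and $\Lambda$ crosses $\Sigma'$ a finite
and odd number of times.

By (i), a loop in $X$ of length at most $\ell$ which contains an edge of
$\Sigma'$ lies in $\tilde M$, so crosses $\Sigma'$ an even number of times.
Hence every loop in $X$ crosses $\Sigma'$ an even number of times, and $\Sigma'$
separates the two ends of $\Lambda$. Finally $(*)$ shows that the image of $Z_0$
misses $\ov U_j$ for $j\geq1$, so an edge of $\hat U$ over this image has only
one preimage under $\mu$. Therefore every edge of $\Lambda$ in $\Sigma_\omega$
is in $\Sigma'$. The two ends of $\Lambda$ thus lie in two different components
of $X\setminus\Sigma_\omega$, and our wall system cuts $g$.
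\end{proof}

Our local homomorphisms will come from Dehn filling. Let $G$ be torsion free and
hyperbolic relative to finitely generated subgroups $P_1,\ldots,P_k$. A
{\it filling} is a quotient $G/K$, where $K$ is the normal closure of subgroups
$N_i\lhd P_i$. It is {\it finite} if each $N_i$ has finite index in $P_i$. A
statement holds for {\it sufficiently long} fillings if it holds whenever the
$N_i$ avoid a certain finite subset of $G\setminus\{1\}$.

Let $\mathcal C$ be the cusped graph of \cite{gm}, obtained from a Cayley graph
of $G$ by attaching a combinatorial horoball along each coset of each $P_i$. The
depth of a vertex is its distance from the Cayley graph. Apart from loops and
multiple edges, $\ov{\mathcal C}=K\backslash\mathcal C$ is the cusped graph of
$G/K$. We use the following known results. There is $\delta$ such that, given
any $D$, all sufficiently long fillings satisfy:

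\smallskip\noindent
(D1) $K\cap P_i=N_i$ and $G/K$ is hyperbolic relative to the $P_i/N_i$. No non
trivial element of $K$ moves a vertex of depth at most $D$ a distance at most $D$
(\cite{os,gm}; this is because $K$ avoids any prescribed finite subset of
$G\setminus\{1\}$).\\
(D2) $\mathcal C$ and $\ov{\mathcal C}$ are $\delta$-hyperbolic (\cite{agm1}
Proposition 2.3), and in each of them the part of a horoball at depth at least
$2\delta$ is convex (\cite{gm} Lemma 3.26).\\
(D3) $K$ is a free product with one factor for each horoball $\mathfrak h$ of
$\ov{\mathcal C}$. This factor is the stabiliser in $K$ of a horoball over
$\mathfrak h$, and so is a conjugate of some $N_i$ (\cite{dgo,sun}).

\smallskip
If the filling is also finite then $G/K$ is hyperbolic. If in addition $G/K$ has
a compact special subgroup $\Gamma$ of finite index and $G$ is finitely
presented, we define $C$, $X$, $Y$ and $\ell$ as above for the preimage of
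$\Gamma$ in $G$.

\begin{lem}\label{hull}
In this situation, if the filling is sufficiently long then there is $\kappa$
with the following property. Each non trivial $g\in K$ is carried by a subgraph
$\Lambda_g$ of $Y$ which either has diameter at most $\kappa$, or lies within
$\kappa$ of every convex subcomplex carrying $g$.
\end{lem}
\begin{proof}
The graphs $X$ and $Y$ are equivariantly quasi-isometric to the Cayley graphs of
$G$ and $G/K$. So we may work in the latter, with uniformly quasiconvex
subgraphs $B$ in place of convex subcomplexes. Peripheral cosets have images of
bounded diameter in $G/K$, which deals with parabolic $g$. Otherwise $g$ is
loxodromic on $\mathcal C$. Let $A$ be the $2\delta$-neighbourhood of the union
of the geodesics joining its fixed points at infinity. The depth zero part of
$A$, along with the peripheral cosets whose horoballs meet $A$, is a connected
$g$-invariant subgraph of the Cayley graph. Let $\Lambda_g$ be its image.

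Suppose that $B$ carries $g$. Let $B_1$ be the union of the geodesics of
$\ov{\mathcal C}$ between vertices of $B$, along with all horoballs that these
geodesics meet. This is $q$-quasiconvex, where $q$ depends only on $\delta$. Let
$B_2$ be its $q$-neighbourhood, so that two vertices of $B_2$ at distance $d$ are
joined in $B_2$ by a path of length at most $d+4q$. Some component $\tilde B$ of
the preimage of $B_2$ in $\mathcal C$ is preserved by $g$. We check that
$\tilde B$ satisfies Lemma \ref{loc} with $c=4q$, provided that (D1) holds with
$D=2L+4q$.

Take $x,y\in\tilde B$ at distance $d\leq L$. If $x$ has depth more than $L+q$
then its horoball lies in $\tilde B$ and contains a geodesic from $x$ to $y$.
Otherwise join the images of $x$ and $y$ in $B_2$ by a path of length at most
$d+4q$. Its lift from $x$ lies in $\tilde B$ and ends at $ky$ for some $k\in K$,
and $k=1$ by (D1).

So $\tilde B$ is uniformly quasiconvex. As it is $g$-invariant, $A$ lies in a
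uniform neighbourhood of it. Since the filling is finite, the Cayley graph of
$G/K$ is quasi-isometrically embedded in $\ov{\mathcal C}$ and meets each
horoball in a set of bounded diameter. Hence, by the Morse lemma, depth zero
vertices near $B_2$ are near $B$. Thus $\Lambda_g$ lies in a neighbourhood of $B$
whose size is independent of $g$ and $B$.
\end{proof}

\begin{thm}\label{rel}
Let $G$ be finitely presented, torsion free and hyperbolic relative to finitely
generated subgroups, each of which acts freely on a CAT(0) cube complex. Suppose
that $G$ has arbitrarily long finite fillings which are virtually compact
special. Then $G$ acts freely on a CAT(0) cube complex.
\end{thm}
\begin{proof}
Take a filling to which Lemma \ref{hull} applies, and let $G'$ be the preimage
of $\Gamma$. By Lemma \ref{cut} it is enough to find three classes on $G'$ which
between them cut all non trivial elements. The first comes from the free action
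of $\Gamma$ on $C$, and cuts every element outside $K$.

For the second, let $W$ be a hyperplane of $C$ with halfspaces $H_1,H_2$, and put
$V_i=H_i^{+\ell}$. Form the bipartite graph $T_W$ whose vertices are the
components of the preimages of $V_1$ and of $V_2$ in $X$, and whose edges are the
components of the preimage of $V_1\cap V_2$. This is a tree, because each loop
of length at most $\ell$ lies over $V_1$ or $V_2$. Send each vertex of $X$ over
$H_i$ to the component over $V_i$ containing it. The ends of an edge of $X$ have
adjacent images if the edge lies over one dual to $W$, and the same image
otherwise. So the preimages of the halfspaces of all the trees $T_W$ form a wall
system for $G'$.

Suppose that this does not cut $g\in K\setminus\{1\}$. Then $g$ fixes a vertex
of every $T_W$, so for every $W$ it is carried by $V_1$ or $V_2$. Hence either
$\Lambda_g$ has diameter at most $\kappa$, or for every $W$ it lies within
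$\kappa$ of $V_1$ or of $V_2$. As $C$ is finite dimensional, two vertices which
are far enough apart are separated by a long sequence of pairwise disjoint
hyperplanes. If $W$ is the middle one then one of these vertices is far from
$V_1$ and the other is far from $V_2$. So in both cases the diameter of
$\Lambda_g$ is bounded independently of $g$. Consequently there is one finite
convex subcomplex $Z_0$ which carries a conjugate of every such $g$.

The stabiliser in $K$ of a component of the preimage of $Z_0$ is finitely
generated. It therefore lies in the free product $Q$ of finitely many of the
factors in (D3). Let $\rho:K\to Q$ kill the other factors. Then $\rho$ kills no
non trivial element carried by $Z_0$. It is local, since conjugation permutes
the $K$-conjugacy classes of factors in the same way that $\Gamma$ permutes the
horoballs of $\ov{\mathcal C}$, and this action is free. Each factor of $Q$ is
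the fundamental group of a non positively curved cube complex, hence so is $Q$
on taking a wedge. Proposition \ref{ext} now supplies the third class.
\end{proof}

It remains to find the fillings when $G=F\rtimes_\phi\Z$. The non trivial maximal
polynomially growing subgroups of $F$ are finitely generated and fall into
finitely many conjugacy classes, whose representatives $F_1,\ldots,F_k$ form a
malnormal family \cite{lev}. So $F$ is hyperbolic relative to the $F_i$ by
\cite{bow}. On replacing $\phi$ by a power, and so $G$ by a finite index
subgroup, we may assume that each $F_i$ is normalised by some $t_i$ with
$\chi(t_i)=1$. Then $G$ is hyperbolic relative to the groups
$P_i=F_i\rtimes\langle t_i\rangle$, whose monodromies grow polynomially
\cite{gl,gho,dl}. Fillings of the kind used in the first half of the next proof
appear in the work of Dahmani, Hughes, Kudlinska and Touikan \cite{dhkt} on
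conjugacy separability.

\begin{lem}\label{fill}
Given finite index subgroups $P_i'\leq P_i$, there are arbitrarily long finite
fillings of $G$ with $N_i\leq P_i'$ which are virtually compact special.
\end{lem}
\begin{proof}
As the $P_i$ are residually finite, we may assume that the $P_i'$ are normal and
avoid any given finite subset of $G\setminus\{1\}$. Choose characteristic finite
index subgroups $F_i'$ of $F_i$, contained in $P_i'$, such that (D1) applies to
the resulting fillings of both $F$ and $G$. Since $G=F\langle t_i\rangle$, the
normal closures of the $F_i'$ in $F$ and in $G$ coincide. So the filling of $G$
has the form $\ov F\rtimes\Z$ with $\ov F$ hyperbolic. It is hyperbolic relative
to the virtually cyclic groups $P_i/F_i'$, and so is itself hyperbolic.

By \cite{dkm}, if both $\ov F$ and $\ov F\rtimes\Z$ are hyperbolic then the
latter acts properly and cocompactly on a CAT(0) cube complex. Thus it is
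virtually compact special by \cite{agol}. Wise's malnormal special quotient
theorem \cite{wbook,agm2} now provides finite index subgroups of the $P_i/F_i'$
such that every finite filling of $\ov F\rtimes\Z$ with kernels inside them is
virtually compact special. Choose such kernels inside $P_i'/F_i'$, and let $N_i$
be their preimages in $P_i$.
\end{proof}

Theorems \ref{poly} and \ref{rel} and Lemma \ref{fill} give a free action of our
finite index subgroup. By Lemma \ref{cut} we have proved Wise's conjecture:

\begin{thm}\label{free}
Every free by cyclic group acts freely on a CAT(0) cube complex.
\end{thm}

\section{The strongest Tits alternative}

Again we begin with polynomial growth. Two ideas in the next proof come from
Section 3 of \cite{but}: the homomorphism used when a loop has two non cyclic
vertex groups, and the parity argument in a mod 2 homology cover.

\begin{prop}\label{tpoly}
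A triangular group $G$ has a finite index subgroup satisfying the strongest Tits
alternative.
\end{prop}
\begin{proof}
Every non cyclic subgroup of $G$ surjects $\Z^2$. For if it is abelian then it is
$\Z^2$, and otherwise by Lemma \ref{basic} (i) it has a non abelian quotient
which is finitely generated, torsion free and nilpotent. Also, by Lemma
\ref{basic} (ii), a cyclic group which meets an edge stabiliser $G_e$ non
trivially lies in $G_e$. Hence:
\begin{quote}
$(\dagger)$ If $A\leq G$ does not fix the edge $e$ of $T$ then some non zero
homomorphism $A\to\Z$ kills $A\cap G_e$.
\end{quote}

By induction on the number of edges, each vertex group
$G_v=F_v\rtimes\langle t_v\rangle$ has a finite index subgroup $G_v'$ satisfying
the alternative. As $F_v$ is a free factor of $F$, there is a characteristic
finite index subgroup $F'$ of $F$ with $F'\cap F_v\leq G_v'$. If $t_v^n\in G_v'$
then $F'\langle t_v^n\rangle\cap G_v\leq G_v'$. So $G$ has a finite index normal
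subgroup $G_1$ all of whose vertex stabilisers satisfy the alternative. Let $G_2$
be the kernel of the natural map $G_1\to H_1(G_1\backslash T;\Z/2)$. We show
that each non abelian $S\leq G_2$ surjects $F_2$.

We are done if $S$ fixes a vertex. If it does not then it contains a hyperbolic
element. For otherwise $S$ would fix an end and each of its elements would fix an
edge, so that $\chi$ would be injective on $S$. Consider the graph of groups for
the action of $S$ on its minimal subtree. If it has a separating edge then
$S=A*_EB$ with $E\neq A,B$, and $(\dagger)$ gives a surjection to $\Z*\Z$. If the
graph has first Betti number at least 2 then we are also done. So we may assume
that it is a circle. If an edge group is trivial then $S=A*\Z$ with $A\neq1$,
which surjects $F_2$. Thus we may assume that all edge groups are infinite
cyclic, so that a cyclic vertex group equals both adjacent edge groups. Not all
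vertex groups are cyclic, or $S$ would preserve a line and be abelian.

Suppose that at least two vertex groups are not cyclic. On collapsing all but
two edges we have
\[S=\langle A*_EB,\,s\ |\ scs^{-1}=d\rangle\]
with $A,B$ not cyclic, $c\in A$ and $d\in B$. Take non zero homomorphisms
$\psi_A:A\to\Z$ and $\psi_B:B\to\Z$ which kill $E$. On multiplying them by
integers, not both zero, we can arrange that $\psi_A(c)=\psi_B(d)$. Then
\[a\mapsto x^{\psi_A(a)},\qquad b\mapsto yx^{\psi_B(b)}y^{-1},\qquad s\mapsto y
\qquad(a\in A,\ b\in B)\]
maps $S$ onto a non abelian subgroup of the free group on $x,y$.

Finally suppose that exactly one vertex group $A=S\cap G_v$ is not cyclic. Then
$S=\langle A,s\,|\,scs^{-1}=d\rangle$, where $c\in A\setminus\{1\}$ fixes the
path from $v$ to $s^{-1}v$. Let $J$ be the centraliser of $c$ in $G_1$. If $c$
fixes the edges $e$ and $ge$, with $g\in G_1$, then $c$ and $g^{-1}cg$ lie in
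$G_e$ and have the same image under $\chi$, so $g\in J$. Thus two edges of our
path have the same image in $J\backslash T$ exactly when they have the same image
in $G_1\backslash T$. As $s\in G_2$, the image of the path in $G_1\backslash T$
crosses each edge an even number of times. Hence so does its image in
$J\backslash T$, which must therefore be closed.

So there is $z\in J$ with $zv=s^{-1}v$. The element $h=sz$ lies in $G_1\cap G_v$
and satisfies $hch^{-1}=d$. We obtain a homomorphism $S\to G_1\cap G_v$ which is
the identity on $A$ and sends $s$ to $h$. If its image is non abelian then this
image surjects $F_2$ by the choice of $G_1$. If the image is abelian then $c=d$,
and $(\dagger)$ gives a surjection from $S$ to $\Z*\langle s\rangle$.
\end{proof}

In the general case a virtually special filling deals with the subgroups whose
image is non abelian. For the others we need the following strengthening of
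(D3), whose proof is in the spirit of the windmill argument of \cite{dgo}.

\begin{lem}\label{cyc}
Let $G$ be torsion free and hyperbolic relative to finitely generated residually
finite subgroups, and let $G/K$ be a sufficiently long finite filling. Suppose
that $\bar g\in G/K$ has infinite order and moves every vertex of
$\ov{\mathcal C}$ more than $100\delta$. Then the preimage of
$\langle\bar g\rangle$ in $G$ is a free product of $\Z$ and conjugates of the
$N_i$.
\end{lem}
\begin{proof}
In this proof ``bounded'' and ``near'' refer to constants depending only on
$\delta$. We take $D$ in (D1) to exceed all of these, and call a vertex deep if
its depth is more than $D$.

Join a vertex of minimal displacement under $\bar g$ to its image by a geodesic.
The translates of this under $\langle\bar g\rangle$ form a $100\delta$-local
geodesic $\alpha$, which is therefore an embedded line and a quasigeodesic with
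bounded constants. Now $\langle\bar g\rangle$ acts freely on the vertices and on
the horoballs of $\ov{\mathcal C}$. So $\alpha$ extends to a $\bar g$-invariant
spanning tree $\mathcal T$ in which the path from each vertex to $\alpha$ is a
shortest such path in $\ov{\mathcal C}$. Lift $\mathcal T$ to $\mathcal C$,
writing $\tilde x$ for the lift of the vertex $x$, and let $g\in G$ be the lift
of $\bar g$ preserving the lifted tree.

A path $\eta$ from $x$ to $y$ in $\ov{\mathcal C}$ lifts to a path from
$\tilde x$ to $[\eta]\tilde y$ for a unique $[\eta]\in K$. This is multiplicative
under concatenation and trivial on paths in $\mathcal T$, and the elements $[e]$
for edges $e$ generate $K$. For deep $x$ let $K_x$ be the stabiliser in $K$ of
the horoball containing $\tilde x$, so that $K_{\bar gx}=gK_xg^{-1}$. We make two
observations.

\smallskip
(1) {\it If $\eta$ has bounded length and starts at $x$ then $[\eta]$ lies in the
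group generated by the $K_w$, for deep $w$ on the path in $\mathcal T$ from $x$
to $\alpha$.} The paths in $\mathcal T$ from the two ends of $\eta$ to $\alpha$
fellow travel, and their endpoints bound an arc of $\alpha$ of bounded length. On
inserting rungs between them, $[\eta]$ becomes a product of elements $[\lambda]$
for bounded loops $\lambda$ based at vertices $w$ of the first path. If $w$ is
not deep then $[\lambda]=1$ by (D1). If it is deep then $\lambda$ stays in a
horoball and $[\lambda]\in K_w$.

(2) {\it If $\eta$ joins deep vertices $x,y$ of a horoball $\mathfrak h$ and
stays near $\mathfrak h$ then $K_x=[\eta]K_y[\eta]^{-1}$.} By (D2), vertices of
$\mathfrak h$ which are near each other are joined by a bounded path inside
$\mathfrak h$. So each excursion of $\eta$ outside $\mathfrak h$ can be pushed
into $\mathfrak h$ across bounded loops through vertices of depth zero. These
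lift to loops by (D1), so the lift of $\eta$ begins and ends in the same horoball.

\smallskip
Choose a deep vertex $x(\mathfrak h)$ in each horoball $\mathfrak h$,
equivariantly under $\bar g$, and let $K'$ be generated by the groups
$K_{x(\mathfrak h)}$. We show by induction on $n=d(\alpha,\mathfrak h)$ that
$K_x\leq K'$ for every deep $x\in\mathfrak h$. Put $x'=x(\mathfrak h)$ and let $u$
be a vertex of $\mathfrak h$ closest to $\alpha$. As $\alpha$ and $\mathfrak h$
are uniformly quasiconvex, there are two cases according to whether $n$ is at
most or more than a suitable positive bounded constant.

In the first case the path in $\mathcal T$ from $x$ to $x'$ stays near
$\mathfrak h$, so $K_x=K_{x'}$ by (2). In the second case the paths in
$\mathcal T$ from $x$ and $x'$ to $\alpha$ pass through vertices $y$ and $y'$
near $u$, and stay near $\mathfrak h$ until then. If $\eta$ is a geodesic from
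$y$ to $y'$ then $K_x=[\eta]K_{x'}[\eta]^{-1}$ by (2). The horoball of a deep
vertex on the path from $y$ to $\alpha$ is at distance at most
$\max(0,d(y,\alpha)-D)<n$ from $\alpha$. So $[\eta]\in K'$ by (1) and induction.
This completes the induction, and (1) applied to edges now gives $K'=K$.

We claim that $K$ is the free product of the $K_{x(\mathfrak h)}$. Take finitely
many of them. Let $\Pi$ be their abstract free product and let $J\leq K$ be the
subgroup that they generate. They are conjugates of distinct free factors in
(D3), so $J$ surjects $\Pi$ by the Kurosh subgroup theorem. As $\Pi$ is finitely
generated and residually finite it is Hopfian, so the natural surjection
$\Pi\to J$ is injective. This proves the claim. Since $\langle g\rangle$ permutes
these factors freely, $K\rtimes\langle g\rangle$ is the free product of
$\langle g\rangle$ and one factor from each orbit.
\end{proof}

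\begin{thm}\label{main}
Every free by cyclic group has a finite index subgroup $H$ such that each
subgroup of $H$ either surjects $F_2$ or is free abelian of rank at most 2.
\end{thm}
\begin{proof}
Pass to the finite index subgroup $G$ described before Lemma \ref{fill}. By that
lemma and Proposition \ref{tpoly}, there is a virtually compact special finite
filling $G/K$ to which Lemma \ref{cyc} applies, and in which each $N_i$ satisfies
the strongest Tits alternative.

An element of $G/K$ which moves a vertex of depth more than $100\delta$ by at
most $100\delta$ preserves a horoball, so has finite order. The elements moving
some other vertex by at most $100\delta$ lie in finitely many conjugacy classes.
As $G/K$ virtually embeds in a right angled Artin group \cite{hwsp}, it is
residually finite. So it has a finite index normal subgroup $\Gamma$ which embeds
in a right angled Artin group, and whose non trivial elements all satisfy the
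hypothesis of Lemma \ref{cyc}. Let $H$ be the preimage of $\Gamma$ and let
$S\leq H$.

If the image of $S$ in $\Gamma$ is non abelian then it surjects $F_2$ by
\cite{am}. Otherwise it is cyclic, because $\Gamma$ is torsion free and
hyperbolic. By (D3) or Lemma \ref{cyc}, and the Kurosh subgroup theorem, $S$ is
then a free product of groups which satisfy the strongest Tits alternative. If at
most one factor is non trivial then $S$ is abelian or surjects $F_2$. If at least
two are non trivial then $S$ surjects $F_2$, since every non trivial subgroup of
a free by cyclic group surjects $\Z$. Finally, abelian subgroups of a free by
cyclic group are free abelian of rank at most 2.
\end{proof}

Linton (\cite{lin} Theorem 1.2) showed that a finitely generated group
$\mathbb F\rtimes\Z$, where $\mathbb F$ is free of any rank, embeds in a free by
cyclic group in our sense. Both of our conclusions pass to subgroups, so we have:

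\begin{co}
If $\mathbb F$ is free of any rank and $\mathbb F\rtimes\Z$ is finitely
generated then $\mathbb F\rtimes\Z$ acts freely on a CAT(0) cube complex and
virtually satisfies the strongest Tits alternative.
\end{co}

\section{Examples}

\noindent{\bf Example 5.1}: The Gersten group\\
The triangular group
\[G=\langle a,t,x,y\ |\ [a,t],\ xtx^{-1}=at,\ yty^{-1}=a^2t\rangle\]
from \cite{ger} has no free action on a finite dimensional CAT(0) cube complex
(see \cite{but} Example 5.2 and \cite{hwpoly}). So finite dimensionality cannot
be added to Theorem \ref{free}. Here $a$ generates one of the exceptional
subgroups in Proposition \ref{vert}. In Proposition \ref{hor} the elements $t$,
$at$ and $a^2t$ shift the two copies of $\Z$ by $(N,N)$, $(N+1,N-1)$ and
$(N+2,N-2)$. Each has $2N$ orbits there, which is what allows $x$ and $y$ to be
defined.

\medskip\noindent{\bf Example 5.2}: Extensions of the Gersten group\\
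For any word $w$ in $a,x,y$ the group $\langle G,z\,|\,ztz^{-1}=wt\rangle$ is
triangular, and for suitable $w$ its monodromy grows quadratically. It inherits
from $G$ the branching which is excluded in the superlinear case of
\cite{hwpoly}, but it acts freely on a CAT(0) cube complex by Theorem \ref{poly}.
We make no claim, here or in general, that our actions are metrically proper, and
the question in \cite{hwpoly} of when such actions exist is not settled by this
paper.

\medskip\noindent{\bf Example 5.3}: The Burns, Karrass, Solitar group\\
The subgroup $\langle a,t,x\,|\,[a,t],\ xtx^{-1}=at\rangle$ of $G$ is free by
cyclic and is generated by $t$ and $x$. As observed in \cite{but}, it cannot
surject $F_2$, since it would then be free. Thus the passage to a finite index
subgroup in Theorem \ref{main} is necessary.

\end{document}
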